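\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\su}{\operatorname{SU}(2)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\boM}{\mathcal M}
\newcommand{\Cu}{\mathcal C}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}

\title{Ergodicity of coexpanding maps and invariant functions on the representation variety of a surface in $\su$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
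\maketitle

\begin{abstract}
We show that a random volume preserving diffeomorphism of a closed connected manifold is ergodic and exponentially mixing as soon as it expands covectors on average. Nothing is assumed about zero Lyapunov exponents or stable manifolds. The maps need only be $C^1$, and the conclusion survives Lipschitz perturbations. The proof compares the logarithms of several Laplace operators. Applying it to a Laplacian built from trace functions, we find free convex cocompact subgroups of the mapping class group of a closed surface $\Sigma$ which act ergodically on $\Hom(\pi_1(\Sigma),\su)/\su$. On the smooth moduli spaces, the mapping class group action is stably ergodic.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two. The space $\Hom(\pi_1(\Sigma),\su)/\su$ carries a finite Liouville measure and a Poisson algebra of trace functions, which has a basis indexed by multicurves \cite{cm}. The mapping class group preserves both, and Goldman proved that its action is ergodic \cite{g97}. His proof, like the later one in \cite{gx}, rests on an integrable structure: a Dehn twist moves each point along an orbit of the circle action attached to the curve. This structure disappears when one perturbs the action, or when one passes to a subgroup containing no Dehn twist.

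In this article we give a proof of ergodicity which withstands both operations. It has nothing specific to surfaces, and our main theorem concerns an arbitrary manifold. Choose a volume preserving diffeomorphism at random, and suppose that the logarithm of the norm of every covector increases in expectation. Such a system is called coexpanding on average. We prove that it is always ergodic.

Several partial results were known. Dolgopyat and Krikorian \cite{dk} obtained ergodicity by a Hopf argument. It requires non-zero Lyapunov exponents and a control of the stable manifolds, and it covers the case where the manifold has dimension two. In any dimension, DeWitt and Dolgopyat \cite{dd} showed that a system which is coexpanding on average has finitely many ergodic components. They proved exponential mixing under the assumption that all its powers are ergodic. Recently DeWitt, Dolgopyat and Zhang \cite{ddz} used multilinear Kakeya estimates to prove ergodicity when, in addition, the strong stable manifolds are sufficiently random. We remove these additional assumptions. We also work with maps which are merely $C^1$, for which the stable manifold theory of Pesin is not available.

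Our argument does not follow orbits. An invariant function has the same spectral measure for the Laplacian $L$ of a metric and for the Laplacian $L_f$ of its pull-back by any map $f$ of the system. On the other hand, coexpansion says that the average of the operators $\log(1+t^2L_f)$ exceeds $\log(1+t^2L)$ at the level of symbols. The Fefferman--Phong inequality then forces the function to belong to $H^1$, and an indicator function in $H^1$ is constant. Since the resolvent is monotone with respect to the metric, rough metrics may be replaced by smooth ones, which explains the low regularity. Logarithmic weights in frequency are familiar from mixing estimates for transport equations, see \cite{leger}. The use of symbols in the present problem comes from \cite{dd}.

The statements are given in sections \ref{sec:results} and \ref{sec:mcg}. Section \ref{sec:cometrics} reformulates coexpansion in terms of metrics and section \ref{sec:regularity} contains the regularity argument. In section \ref{sec:moduli} we estimate the growth of trace functions under Dehn twists. The theorems are deduced in section \ref{sec:consequences}. Section \ref{sec:geometry} deals with the singularities of the representation space.

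\subsection{Results}\label{sec:results}

Let $M$ be a closed connected Riemannian manifold with a smooth positive probability measure $m$. A diffeomorphism $f$ sends a covector $\xi$ at $x$ to the covector $f_*\xi=\xi\circ(D_xf)^{-1}$ at $f(x)$. Let $\mu$ be a compactly supported probability measure on the group of $C^1$ diffeomorphisms preserving $m$. Following \cite{dd}, we say that $\mu$ is {\em coexpanding on average} if there is an integer $N\ge1$ such that
\begin{equation}\label{eq:coexp}
\int\log\frac{|f_*\xi|}{|\xi|}\,d\mu^{*N}(f)>0\qquad\text{for every non-zero }\xi\in T^*M.
\end{equation}
For symplectic maps, one may equivalently use tangent vectors.

\begin{theo}\label{the:ergodic}
If $\mu$ is coexpanding on average, then any measurable subset of $M$ which is invariant under $\mu$-almost every map has measure $0$ or $1$. The same holds for the diagonal action on $M^k$, for every $k\ge1$.
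\end{theo}

Introduce the averaging operator $Pu=\int u\circ f\,d\mu(f)$, and denote by $H^\sigma$ the Sobolev space of order $\sigma$.

\begin{theo}\label{the:mixing}
If $\mu$ is coexpanding on average, then for any small enough $\sigma>0$ there exist $C>0$ and $\theta<1$ such that
$$\Bigl\|P^nu-\int u\,dm\Bigr\|_{H^\sigma}\le C\theta^n\|u\|_{H^\sigma},\qquad u\in H^\sigma,\ n\ge0 .$$
Moreover, let $f_1,f_2,\ldots$ be independent with law $\mu$, let $u\in H^\sigma$ have mean zero and let $v\in L^2$. Then almost surely $\int(u\circ f_n\circ\cdots\circ f_1)\,v\,dm$ tends to zero exponentially fast.
\end{theo}

Embed $M$ in a Euclidean space. A homeomorphism $\psi$ of $M$ will be called {\em $\ep$-close to the identity} if the uniform norm and the Lipschitz constant of $\psi-\mathrm{id}$ are at most $\ep$.

\begin{theo}\label{the:stable}
Assume that $\mu$ is finitely supported and coexpanding on average. There is $\ep>0$ such that the conclusions of Theorems \ref{the:ergodic} and \ref{the:mixing} still hold when each map $f$ of the support is replaced by $\psi_f\circ f$, where $\psi_f$ is any homeomorphism preserving $m$ and $\ep$-close to the identity.
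\end{theo}

\subsection{The mapping class group}\label{sec:mcg}

Let $\pi$ be the fundamental group of a compact oriented surface of genus $g\ge2$ with one boundary component. For $\kappa\in[-2,2]$, let $\boM_\kappa$ be the space of conjugacy classes of morphisms $\pi\to\su$ whose boundary trace is $\kappa$. Thus $\boM_2$ is the representation space of the closed surface. It is singular along the reducible representations. For $\kappa<2$, the space $\boM_\kappa$ is a closed manifold.

Let $\Mod$ be the mapping class group of the closed surface if $\kappa=2$, and that of the once punctured surface otherwise. It acts on $\boM_\kappa$ and preserves the Liouville measure.

\begin{theo}\label{the:subgroups}
Let $\kappa\in[-2,2]$. There exist a symmetric probability measure $\mu$ on $\Mod$, supported on finitely many powers of Dehn twists, and an integer $k_0$ with the following property. Fix $k\ge k_0$ and let $\phi_1,\ldots,\phi_k$ be independent with law $\mu^{*n}$. With probability tending to $1$ as $n\to\infty$, the group generated by the $\phi_i$ is free and convex cocompact, and its action on $\boM_\kappa$ is ergodic and weakly mixing.
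\end{theo}

Every non-trivial element of such a group is pseudo-Anosov, so no circle action is left.

\begin{theo}\label{the:stable-mcg}
Let $\kappa<2$ and let $S$ be a finite generating set of $\Mod$. There is $\ep>0$ such that, for any measure preserving homeomorphisms $\psi_s$ of $\boM_\kappa$ which are $\ep$-close to the identity, the group generated by the maps $\psi_s\circ s$, $s\in S$, acts ergodically.
\end{theo}

The perturbed maps are not required to satisfy any relation. Expansion on average for moduli spaces of dimension two was studied in \cite{chung,cd}, and related infinitesimal questions for Veech groups in \cite{fglm}. Our method gives no information on a single pseudo-Anosov map, and we do not know whether $k_0=2$ is possible.

\section{Cometrics}\label{sec:cometrics}

\subsection{Bounded geometry}

Because of the singularities of $\boM_2$, we need some non-compact manifolds. A reader interested only in section \ref{sec:results} may assume that $M$ is closed.

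Let $M$ be a manifold of dimension $d$ with a smooth positive measure $m$. We say that $(M,m)$ has {\em bounded geometry} when it is equipped with an atlas of charts $U_\al\simeq(-2,2)^d$ such that
\begin{itemize}
\item[-] the cubes $(-1,1)^d$ cover $M$, and each $U_\al$ meets a bounded number of other charts;
\item[-] the derivatives of any given order of the transition maps are uniformly bounded;
\item[-] in each chart, $m$ is a constant multiple of the Lebesgue measure.
\end{itemize}
Any closed manifold has such an atlas, and the notion is stable under products.

A {\em cometric} is a measurable field of positive definite quadratic forms on $T^*M$. It is {\em tame} if it is smooth and if, in the charts, the inverse of its matrix and the derivatives of any given order of its matrix are uniformly bounded. We fix a tame cometric $q$. The corresponding Riemannian metric is complete. Let $H^1$ be the space of $u\in L^2(M,m)$ whose differential is square integrable.

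If a cometric $h$ is bounded above and below by positive multiples of $q$, the form $u\mapsto\int h(du)\,dm$ is closed on $H^1$. We denote by $L_h$ the associated non-negative self-adjoint operator.

Let $f$ be a bi-Lipschitz homeomorphism preserving $m$. It defines almost everywhere a cometric $q_f(\xi)=q(f_*\xi)$, and for $v\in H^1$ we have
\begin{equation}\label{eq:natural}
\int q_f(dv)\,dm=\int q\bigl(d(v\circ f^{-1})\bigr)\,dm .
\end{equation}

\subsection{Coexpanding random maps}

By a {\em random map} we mean a random bi-Lipschitz homeomorphism $f$ preserving $m$. We call it {\em coexpanding} if there exist $\lambda>0$ and a random tame cometric $h$, taking only finitely many values, such that almost surely $h\le q_f$ almost everywhere, and
\begin{equation}\label{eq:H}
\E\log h(\xi)\ge\log q(\xi)+\lambda\qquad\text{for all }\xi\ne0 .
\end{equation}

\begin{lem}\label{lem:minorant}
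Let $M$ be closed and let $\mu$ satisfy (\ref{eq:coexp}). Then a map with law $\mu^{*N}$ is coexpanding. If $\mu$ is finitely supported, this remains true after a small enough perturbation as in Theorem \ref{the:stable}.
\end{lem}

\begin{proof}
Let $q$ be the cometric of the Riemannian structure. By compactness of the unit sphere bundle, there is $\lambda>0$ such that $\E\log q_f\ge\log q+3\lambda$. The cometrics $q_f$, for $f$ in the support of $\mu^{*N}$, are continuous and form a compact set for the uniform topology. So the support is a finite union of disjoint Borel sets, on each of which $e^{-2\lambda}q_f\le h\le e^{-\lambda}q_f$ for some smooth cometric $h$. This gives (\ref{eq:H}).

Let $f'$ be the perturbation of a product $f$ of $N$ maps. By the chain rule, which holds almost everywhere, and by the uniform continuity of the differentials of the unperturbed maps, $q_{f'}\ge e^{-\lambda}q_f\ge h$ when $\ep$ is small.
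\end{proof}

\begin{lem}\label{lem:product}
If $f$ is coexpanding on $M$, then so is its diagonal action on $M^k$.
\end{lem}

\begin{proof}
Use the cometrics $\sum_jq(\xi_j)$ and $\sum_jh(\xi_j)$, omitting the indices with $\xi_j=0$. The function $\log\sum_je^{x_j}$ is convex and increasing in each variable. Hence
$$\E\log\sum_jh(\xi_j)\ge\log\sum_j e^{\E\log h(\xi_j)}\ge\lambda+\log\sum_jq(\xi_j).\qedhere$$
\end{proof}

\section{Regularity of invariant functions}\label{sec:regularity}

In this section $(M,m)$ has bounded geometry. Our goal is the following statement.

\begin{prop}\label{prop:H1}
Let $f$ be a coexpanding random map. If $u\in L^2$ satisfies $u\circ f=u$ almost surely, then $u\in H^1$.
\end{prop}

\subsection{A minimization problem}

For $s>0$, set $R_s(h)=(1+s^2L_h)^{-1}$ and
$$K_s(h,u)=\inf_{v\in H^1}\Bigl(\|u-v\|^2+s^2\int h(dv)\,dm\Bigr).$$
The infimum is reached at $v=R_s(h)u$, so that
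\begin{equation}\label{eq:K}
K_s(h,u)=\|u\|^2-\la R_s(h)u,u\ra .
\end{equation}

\begin{lem}\label{lem:monotone}
Under the assumptions of Proposition \ref{prop:H1}, for every $s>0$,
$$\bigl\la\bigl(R_s(q)-\E R_s(h)\bigr)u,u\bigr\ra\le0 .$$
\end{lem}

\begin{proof}
The quantity $K_s(h,u)$ increases with $h$. Using (\ref{eq:natural}) and the invariance of $m$ and $u$, we get almost surely
$$K_s(h,u)\le K_s(q_f,u)=K_s(q,u\circ f^{-1})=K_s(q,u).$$
Take the expectation and apply (\ref{eq:K}).
\end{proof}

The maps play no further role in the proof. From now on, only finitely many smooth cometrics are involved.

\subsection{The resolvent}

We use the semi-classical Weyl calculus, for which we refer to \cite{zworski}. Let $S^0$ be the space of smooth functions $a$ on $T^*M$ satisfying
$$|\partial_x^\beta\partial_\xi^{\beta'}a|\le C_{\beta,\beta'}(1+|\xi|)^{-|\beta'|}$$
uniformly in the charts. Choose a partition of unity $(\chi_\al)$ and real functions $\zeta_\al$ equal to $1$ on a fixed neighborhood of the support of $\chi_\al$. We take them compactly supported in $U_\al$, with uniformly bounded derivatives. Define
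$$\Op_s(a)=\sum_\al\zeta_\al\,(\chi_\al a)^w(x,sD)\,\zeta_\al,\qquad 0<s\le1 .$$
Observe that $\Op_s(1)=1$, and that $\Op_s(a)$ is obtained by applying $\Op_1$ to the function $a(x,s\xi)$.

We need two standard facts about $a\in S^0$. Both follow from their versions on $\R^d$, since the charts have bounded overlap.
\begin{itemize}
\item[-] The operators $\Op_s(a)$ are uniformly bounded on $L^2$. As $s\to0$ they converge strongly to the multiplication by $a(x,0)$.
\item[-] If $a\ge0$, then $\Op_s(a)\ge-Cs^2$. This is the Fefferman--Phong inequality \cite[Theorem 18.6.8]{hormander}.
\end{itemize}
Below, $O(s^j)$ refers to the operator norm on $L^2$.

\begin{lem}\label{lem:resolvent}
For a tame cometric $h$, one has $R_s(h)=\Op_s\bigl((1+h)^{-1}\bigr)+O(s^2)$.
\end{lem}

\begin{proof}
In a chart, $m$ is proportional to the Lebesgue measure, so $L_h=\sum D_jh^{jk}D_k$. The Weyl symbol of $s^2L_h$ is therefore $h+s^2b(x)$, where $b$ is bounded with all its derivatives. There is no term of order $s$.

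Put $r=(1+h)^{-1}$. The Poisson bracket $\{h,r\}$ vanishes, and the composition formula gives
$$(1+s^2L_h)\,\zeta_\al(\chi_\al r)^w\zeta_\al=\chi_\al+\frac{s}{2i}\,\zeta_\al\bigl(r\{h,\chi_\al\}\bigr)^w\zeta_\al+O(s^2).$$
Here the terms containing a derivative of $\zeta_\al$ are $O(s^\infty)$, because the supports are disjoint.

We sum over $\al$. The principal symbol of an operator does not depend on the chart, and $\sum_\al r\{h,\chi_\al\}=0$. So the sum of the operators $\zeta_\al(r\{h,\chi_\al\})^w\zeta_\al$ is $O(s)$. It follows that $(1+s^2L_h)\Op_s(r)=1+O(s^2)$. We conclude by multiplying on the left by $R_s(h)$, whose norm is at most $1$.
\end{proof}

\subsection{The basic computation}

Consider the two functions
$$p=\E\log(1+h)-\log(1+q),\qquad e=\frac1{1+q}-\E\frac1{1+h}.$$
The cometrics involved are tame and finite in number, so $p$ and $e$ belong to $S^0$. Moreover $p(x,0)=0$ and
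\begin{equation}\label{eq:primitive}
s\,\partial_s\bigl(p(x,s\xi)\bigr)=2e(x,s\xi).
\end{equation}

\begin{lem}\label{lem:convex}
One has $p\ge\lambda\,q/(1+q)$.
\end{lem}

\begin{proof}
The function $G(y)=\log(1+e^y)$ is convex and increasing. By (\ref{eq:H}), at any non-zero covector,
$$\E\,G(\log h)\ge G(\log q+\lambda)\ge G(\log q)+\lambda G'(\log q).$$
It remains to note that $G'(\log q)=q/(1+q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H1}]
Lemmas \ref{lem:monotone} and \ref{lem:resolvent} give $\la\Op_s(e)u,u\ra\le Cs^2\|u\|^2$. Multiply by $2/s$ and integrate over $[\tau,t]$, where $0<\tau<t\le1$. By (\ref{eq:primitive}),
$$\la\Op_t(p)u,u\ra-\la\Op_\tau(p)u,u\ra\le Ct^2\|u\|^2 .$$
Since $p$ vanishes on the zero section, the second term tends to $0$ with $\tau$. Thus
$$\la\Op_t(p)u,u\ra\le Ct^2\|u\|^2 .$$
By Lemma \ref{lem:convex} and the Fefferman--Phong inequality, the same bound holds for the symbol $\lambda q/(1+q)$, with another constant. By Lemma \ref{lem:resolvent} again,
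$$\Op_t\Bigl(\frac q{1+q}\Bigr)=t^2L_q(1+t^2L_q)^{-1}+O(t^2).$$
Dividing by $t^2$, we see that $\la L_q(1+t^2L_q)^{-1}u,u\ra$ remains bounded as $t\to0$. By the spectral theorem and monotone convergence, $u$ lies in the form domain of $L_q$, which is $H^1$.
\end{proof}

\begin{coro}\label{cor:ergodic}
Assume that $M$ is connected and that $m$ is finite. Then a coexpanding random map acts ergodically on $M^k$ for every $k\ge1$.
\end{coro}

\begin{proof}
By Lemma \ref{lem:product} we may take $k=1$. The indicator function $u$ of an invariant set belongs to $L^2$, hence to $H^1$. Differentiating $u^2=u$ gives $(2u-1)\,du=0$. So $du=0$ and $u$ is constant.
\end{proof}

\section{Moduli spaces and Dehn twists}\label{sec:moduli}

Fix $\kappa\in[-2,2]$ and write $\boM=\boM_\kappa$. The irreducible representations form a connected symplectic manifold $\boM^\circ$, whose Liouville measure $m$ is finite. We use the following classical facts, see \cite{g86,g97,gx}.
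\begin{itemize}
\item[-] The trace functions form an algebra which is stable under the Poisson bracket. They separate the points of $\boM$ and the tangent vectors of $\boM^\circ$.
\item[-] Given a basis of the free group $\pi$, this algebra is generated by the traces of the products of at most three distinct basis elements. For each subset of the basis, one order of the factors and one choice of exponents $\pm1$ suffice.
\item[-] Let $\ga$ be a simple curve, with holonomy of trace $2\cos\theta_\ga$. Where this holonomy is not central, $\theta_\ga$ generates a Hamiltonian circle action. The Dehn twist $T_\ga$ is the flow of $\theta_\ga$ at a time proportional to $\theta_\ga$.
\end{itemize}

\subsection{A cometric from trace functions}

View the surface as a disc with $2g$ bands, whose ends appear on the boundary of the disc in the order $1,\ldots,2g,1,\ldots,2g$. The cores $x_i$ of the bands form a basis of $\pi$. For $i<j<k$, the words
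$$x_i,\qquad x_ix_j^{-1},\qquad x_ix_kx_j^{-1}$$
are represented by simple curves. These curves are non-separating, because they are non-zero in homology. Let $\Cu$ be the set they form. The traces $f_\ga$, $\ga\in\Cu$, generate the algebra of trace functions. They are the coordinates of a map $F:\boM\to\R^\Cu$, which is injective and is an immersion on $\boM^\circ$.

Let $X_\ga$ be the Hamiltonian vector field of $f_\ga$. We define a cometric on $\boM^\circ$ by
$$q(\xi)=\sum_{\ga\in\Cu}\xi(X_\ga)^2 .$$
The associated Laplacian is $L_qu=-\sum_\ga\{f_\ga,\{f_\ga,u\}\}$. If $v$ is the vector symplectically dual to $\xi$, then $q(\xi)=|dF(v)|^2$.

\begin{lem}\label{lem:bounded}
The space $(\boM^\circ,m)$ has an atlas of bounded geometry in which $q_\phi$ is tame for every $\phi\in\Mod$.
\end{lem}

For $\kappa<2$ this is immediate, since $\boM^\circ$ is closed. The case $\kappa=2$ is treated in section \ref{sec:geometry}.

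Let $Z$ be the closure in $\boM\times\R^\Cu$ of the set of pairs $(x,dF(v))$, where $x\in\boM^\circ$, $v\in T_x\boM^\circ$ and $|dF(v)|=1$. It is compact. Given $(x,\eta)\in Z$ and a trace function $Q(F)$, with $Q$ a polynomial, set
$$\eta\bigl(Q(F)\bigr)=dQ_{F(x)}(\eta).$$
By continuity, this does not depend on the choice of $Q$. So $\eta$ is a derivation at $x$ of the algebra of trace functions, and it is a tangent vector if $x\in\boM^\circ$.

A mapping class $\phi$ acts on these derivations by $(\phi_*\eta)(f)=\eta(f\circ\phi)$. In the coordinates $F$, the maps $\phi$ and $\phi^{-1}$ are polynomial. It follows that $|\phi_*\eta|$ is a positive Lipschitz function on $Z$, and that the normalized action of $\phi$ on $Z$ is Lipschitz. Since $\phi$ is symplectic,
\begin{equation}\label{eq:dual}
q_\phi(\xi)=|\phi_*\eta|^2\,q(\xi)
\end{equation}
when $\eta$ is the normalization of the vector dual to $\xi$.

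\subsection{Growth under a twist}

Fix a non-separating simple curve $\ga$ and write $T=T_\ga$. Choose a standard basis $a,b,a_2,b_2,\ldots,a_g,b_g$ of $\pi$ such that $a$ represents $\ga$ and $T$ sends $b$ to $ba$, the other generators being fixed.

The first lemma says that the powers of a twist cannot contract a vector by much on average. We use Nazarov's inequality \cite{nazarov}: if $y(s)=\sum_{l=1}^nc_le^{i\omega_ls}$ with real $\omega_l$, and if $E$ is a subset of positive measure of an interval $J$, then
$$\sup_J|y|\le\Bigl(\frac{C|J|}{|E|}\Bigr)^{n-1}\sup_E|y|,$$
where $C$ is an absolute constant. Applying it to the sublevel sets of $|y|$ gives
\begin{equation}\label{eq:nazarov}
\frac1{|J|}\int_J\log|y|\ge\log\sup_J|y|-C_n .
\end{equation}
These inequalities extend to locally uniform limits of such sums. In particular they hold with $n=4$ for the solutions of $(\partial_s^2+\theta^2)^2y=0$, uniformly in $\theta\in\R$.

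\begin{lem}\label{lem:loss}
There is a constant $C$ such that, for all $(x,\eta)\in Z$ and $N\ge1$,
$$\frac1{2N+1}\sum_{|j|\le N}\log|T^j_*\eta|\ \ge\ \log\max_{|j|\le N}|T^j_*\eta|-C .$$
\end{lem}

\begin{proof}
By density we may assume that $\eta$ is a tangent vector at $x=[\rho]\in\boM^\circ$. Let $W$ be the set of products of at most three distinct elements of our basis. Their traces generate the algebra of trace functions and $\boM$ is compact. So the norm of a derivation is uniformly comparable to the maximum of its absolute values on the functions $\tr w$, $w\in W$.

For $w\in W$, put $y_j=(T^j_*\eta)(\tr w)$. It is enough to bound the left-hand side from below by $\log\max_{|j|\le N}|y_j|-C$, for each $w$. This is clear if $b$ does not occur in $w$, because $y_j$ is then constant.

Otherwise $y_j=\eta(\tr(w'a^j))$ for a word $w'$ independent of $j$. Choose $\epsilon=\pm1$ such that $\epsilon\rho(a)$ has non-negative trace. For representations near $\rho$, the image of $a$ is $\epsilon\exp A$, where $A$ depends smoothly on the representation. The eigenvalues of $A$ are $\pm i\theta$, the function $\theta^2$ is smooth, and $\theta\in[0,\pi/2]$ at $\rho$. The function $Y(s)=\tr(\rho(w')\exp sA)$ satisfies $Y''+\theta^2Y=0$. Its derivative $y(s)$ in the direction $\eta$ thus satisfies
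$$(\partial_s^2+\theta^2)^2y=0,\qquad y(j)=\epsilon^jy_j .$$

For $\theta\in[0,\pi/2]$, a solution of this equation is determined by its values at four consecutive integers. By compactness in $\theta$,
$$\sup_{[j,j+1]}|y|\le C\max_{0\le l\le3}|y_{j+l}|\le C'|T^j_*\eta| .$$
The second inequality holds because $T$ changes norms by a bounded factor. We take logarithms, sum over $j$ and apply (\ref{eq:nazarov}) on $J=[-N,N+1]$.
\end{proof}

\begin{lem}\label{lem:gain}
Let $(x,\eta)\in Z$. If $\eta(\tr a)\ne0$, then the sequence $|T^j_*\eta|$, $j\in\Z$, is unbounded.
\end{lem}

\begin{proof}
Assume first that $x\in\boM^\circ$. The holonomy along $\ga$ is not central, since $\pm1$ are critical points of the trace, and $d\theta_\ga(\eta)\neq0$. So the generator $V$ of the circle action does not vanish on the orbit of $x$. The vector $T^j_*\eta$ is the sum of a bounded term and of $c\,j\,d\theta_\ga(\eta)\,V$, where $c$ is a non-zero constant. It is therefore unbounded.

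Assume now that $x=[\rho]$ is reducible. Then $\kappa=2$ and we may take $\rho$ diagonal. Suppose that the sequence is bounded. Let $w$ be a word in the generators other than $b$, and set
$$s_j=\tr\rho(wba^j),\qquad y_j=\eta\bigl(\tr(wba^j)\bigr).$$
Both sequences are bounded. The trace identity and its derivative read
\begin{align*}
s_{j+1}+s_{j-1}&=\tr\rho(a)\,s_j,\\
y_{j+1}+y_{j-1}&=\tr\rho(a)\,y_j+\eta(\tr a)\,s_j .
\end{align*}
So the bounded sequence $D_j=y_{j+1}s_j-y_js_{j+1}$ satisfies $D_j-D_{j-1}=\eta(\tr a)\,s_j^2$, and $(s_j)$ is square summable. The characteristic roots of its recurrence have modulus one, hence $s_j=0$ for all $j$.

We have shown that $\tr\rho(wb)=0$ for every $w$. As $\rho$ is diagonal, $\rho(b)$ has eigenvalues $\pm i$ and all the other generators are sent to $\pm1$. In particular $\tr a=\pm2$ and $\tr b=\tr ab=0$ at $x$. Differentiating Fricke's formula
$$\tr[a,b]=(\tr a)^2+(\tr b)^2+(\tr ab)^2-\tr a\,\tr b\,\tr ab-2,$$
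we obtain $\eta(\tr[a,b])=\pm4\,\eta(\tr a)\ne0$.

On the other hand, on $\boM_2$ we have $\tr[a,b]=\tr c$ with $c=\prod_{i\ge2}[a_i,b_i]$. Write the images of $a_2,\ldots,b_g$ as unit quaternions $r_l+Y_l$, with $r_l$ real and $Y_l$ imaginary. Then $\tr c$ is a polynomial in the $r_l$, the scalar products $\la Y_l,Y_{l'}\ra$ and the determinants $\det(Y_l,Y_{l'},Y_{l''})$, all of which are trace functions. At $x$ we have $Y_l=0$ and $r_l=\pm1$, and identically $r_l^2=1-|Y_l|^2$. Hence $\eta(\tr c)$ is a linear combination of the values of $\eta$ on the scalar products and determinants. Its coefficients are those of the quadratic and cubic terms in the Taylor expansion of $\tr c$ with respect to the free variables $Y_l$. But $\tr c-2=-|c-1|^2$ vanishes to order four. So $\eta(\tr c)=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:twists}
For $N$ large enough, let $\phi=T_\ga^j$, where $\ga$ is uniform in $\Cu$ and $j$ is uniform in $\{-N,\ldots,N\}$. Then $\E\log|\phi_*\eta|\ge1$ on $Z$.
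\end{prop}

\begin{proof}
Any $(x,\eta)\in Z$ satisfies $\eta(f_\ga)\ne0$ for some $\ga\in\Cu$. Fix $B>1$. By Lemma \ref{lem:gain}, the open subsets of $Z$ defined by
$$\max_{\ga\in\Cu}\ \max_{|j|\le N}|(T_\ga^j)_*\eta|>B$$
increase with $N$ and cover $Z$. So one of them is equal to $Z$.

Apply Lemma \ref{lem:loss} to every curve of $\Cu$. The maximum on its right-hand side is always at least $1$, and it exceeds $B$ for at least one curve. Thus $\E\log|\phi_*\eta|\ge|\Cu|^{-1}\log B-C$, where $C$ does not depend on $B$. It suffices to choose $B$ large.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Ergodicity and mixing}

Theorem \ref{the:ergodic} follows from Lemma \ref{lem:minorant} and Corollary \ref{cor:ergodic}. The next proof follows the scheme of \cite{dd}. Monotonicity is what allows rough maps.

\begin{proof}[Proof of Theorem \ref{the:mixing}]
Let $f$ have law $\mu^{*N}$ and let $h$ be given by Lemma \ref{lem:minorant}. The ratio $h/q$ is bounded above and below. By (\ref{eq:H}), for small $\sigma\in(0,1)$,
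$$\E\,(h/q)^{-\sigma}\le1-\sigma\lambda+C\sigma^2=:\theta_0<1 .$$
Endow $H^{-\sigma}$ with the norm $\|u\|_{-\sigma}^2=\la(1+L_q)^{-\sigma}u,u\ra$.

The operator $(1+L)^{-\sigma}$ is an integral of resolvents of $L$ against a positive measure, so it decreases when the cometric increases. Together with (\ref{eq:natural}), this gives
$$\|u\circ f^{-1}\|^2_{-\sigma}=\la(1+L_{q_f})^{-\sigma}u,u\ra\le\la(1+L_h)^{-\sigma}u,u\ra .$$
Hence the operator $\mathcal Lu=\E(u\circ f^{-1})$ satisfies
$$\|\mathcal Lu\|^2_{-\sigma}\le\la\E(1+L_h)^{-\sigma}u,u\ra .$$
By \cite{seeley},
$$(1+L_q)^{\sigma/2}\,\E(1+L_h)^{-\sigma}\,(1+L_q)^{\sigma/2}$$
is a pseudodifferential operator of order zero with principal symbol $\E(h/q)^{-\sigma}$. Its essential norm is at most $\theta_0$. So the essential norm of $\mathcal L$ on $H^{-\sigma}$ is at most $\sqrt{\theta_0}$. The same is true of its transpose, which is $P^N$ acting on $H^\sigma$.

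The part of the spectrum of $P^N$ lying in $\{|z|\ge1\}$ therefore consists of eigenvalues of finite multiplicity. Since $P$ is a contraction of $L^2\supset H^\sigma$, they have modulus one and carry no Jordan block. If $P^Nu=zu$ with $|z|=1$, the strict convexity of $L^2$ implies that $u\circ f=zu$ almost surely. Then $u(x)\overline{u(y)}$ is an invariant function on $M^2$, and $u$ is constant by Corollary \ref{cor:ergodic}. So $P^N$ has spectral radius less than $1$ on the functions of mean zero. Since $P$ is bounded on $H^\sigma$, the first assertion follows.

By Lemma \ref{lem:product}, the same argument applies to the averaging operator $P_2$ of the diagonal action on $M^2$. If $u\in H^\sigma$ has mean zero, so does $u\otimes\bar u\in H^\sigma(M^2)$. Therefore
$$\E\Bigl|\int(u\circ f_n\circ\cdots\circ f_1)\,v\,dm\Bigr|^2=\int P_2^n(u\otimes\bar u)\,(v\otimes\bar v)\,dm^{\otimes2}$$
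decays exponentially. We conclude by the Borel--Cantelli lemma.
\end{proof}

These proofs use only that the maps are uniformly bi-Lipschitz and that a product of $N$ of them is coexpanding. So the second part of Lemma \ref{lem:minorant} gives Theorem \ref{the:stable}.

\subsection{Subgroups and perturbations of the mapping class group}

Let $\mu$ be the law of the random twist of Proposition \ref{prop:twists}, with $N\ge1$.

\begin{proof}[Proof of Theorem \ref{the:stable-mcg}]
By (\ref{eq:dual}) and Proposition \ref{prop:twists}, $\mu$ is coexpanding on average on the closed manifold $\boM_\kappa$. Write each element $\phi$ of its support as a word in $S$, and evaluate this word on the perturbed generators. The result has the form $\psi\circ\phi$, where $\psi$ preserves the measure and is as close to the identity as we wish when $\ep$ is small. By Theorem \ref{the:stable}, these maps already generate an ergodic group.
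\end{proof}

\begin{proof}[Proof of Theorem \ref{the:subgroups}]
Let $\phi$ have law $\mu^{*n}$ and fix a point of $Z$. Then $\log|\phi_*\eta|$ is a sum of $n$ increments. They are bounded in absolute value by a constant $C_0$, and their conditional expectations are at least $1$ by Proposition \ref{prop:twists}. Azuma's inequality gives $c>0$, independent of the point, such that
$$\operatorname{Prob}\bigl(\log|\phi_*\eta|\le n/2\bigr)\le e^{-cn}.$$

Choose $\delta>0$ with $(1-\delta)/2-\delta C_0\ge1/4$. The probability that the above event occurs for at least $\delta k$ of the elements $\phi_1,\ldots,\phi_k$ is at most $2^ke^{-c\delta kn}$. Otherwise we have
\begin{equation}\label{eq:sample}
\frac1k\sum_{i=1}^k\log|(\phi_i)_*\eta|\ge\frac n4 .
\end{equation}

The left-hand side of (\ref{eq:sample}) is a Lipschitz function on $Z$, with constant at most $e^{C_1n}$. Indeed each $\phi_i$ is a product of $n$ elements of a finite set, and these act on $Z$ by Lipschitz maps. Since $Z$ is a bounded subset of a Euclidean space, it has an $e^{-C_1n}$-dense subset of cardinality at most $e^{C_2n}$. Take $k_0>C_2/(c\delta)$. For $k\ge k_0$, with probability tending to $1$, inequality (\ref{eq:sample}) holds on the whole of this subset. Its left-hand side is then at least $n/4-1$ everywhere on $Z$.

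By (\ref{eq:dual}) and Lemma \ref{lem:bounded}, for $n>4$ a uniformly chosen $\phi_i$ is then a coexpanding random map of $\boM^\circ$, with $h=q_{\phi_i}$. Corollary \ref{cor:ergodic} shows that the group generated by the $\phi_i$ is ergodic on $\boM^\circ$ and on its square. So it is weakly mixing.

Finally, the curves of $\Cu$ fill the surface, so the support of $\mu$ generates a group acting non-elementarily on the curve complex. By a theorem of Taylor and Tiozzo \cite{tt}, with probability tending to $1$ the $\phi_i$ freely generate a group whose orbits are quasi-isometrically embedded in this complex. Such a group is convex cocompact \cite{kl}.
\end{proof}

\section{On the geometry of the moduli space}\label{sec:geometry}

It remains to prove Lemma \ref{lem:bounded} for $\kappa=2$. The point is that the Hamiltonian flows of trace functions never reach the reducible representations, so that the metric defined by $q$ sends the singularities to infinity. We use the following quantitative Frobenius theorem, which goes back to Nagel, Stein and Wainger. It is contained in \cite[Theorem 4.1]{street}.

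\begin{theo}\label{the:street}
Let $X_1,\ldots,X_l$ be smooth vector fields on a Euclidean space, and let $\mathcal O$ be a bounded orbit of this family, of dimension $d$. Assume that the $X_i$ span the tangent spaces of $\mathcal O$, and that $[X_i,X_j]=\sum_kc_{ij}^kX_k$ on $\mathcal O$, where the $c_{ij}^k$ are smooth functions on the ambient space.

Then every point of $\mathcal O$ is the center of a chart, defined on a ball of fixed radius in $\R^d$, with the following properties. The derivatives of any given order of the $X_i$ are bounded, and some $d$ of the $X_i$ have a determinant bounded away from zero. All the bounds are independent of the point.
\end{theo}

\begin{proof}[Proof of Lemma \ref{lem:bounded}]
Identify $\boM^\circ$ with its image under $F$. We have $\{f_\ga,f_\delta\}=Q_{\ga\delta}(F)$ for some polynomials $Q_{\ga\delta}$. So the $X_\ga$ extend to polynomial vector fields on $\R^\Cu$, and on $\boM^\circ$
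$$[X_\ga,X_\delta]=\pm\sum_{\beta\in\Cu}\partial_\beta Q_{\ga\delta}(F)\,X_\beta .$$
Their flows on $\boM^\circ$ are Go\-ld\-man's twist flows, which are complete \cite{g86}. As the $X_\ga$ span the tangent spaces and $\boM^\circ$ is connected, $\boM^\circ$ is an orbit. Theorem \ref{the:street} applies.

In the resulting charts, $q$ is uniformly smooth and uniformly elliptic. The transition maps are isometries between such metrics, so their derivatives are uniformly bounded.

Write $m=e^w\,dy$ in one of these charts. Hamiltonian vector fields preserve $m$, that is $X_\ga w=-\operatorname{div}X_\ga$. Hence $dw$ is uniformly bounded with all its derivatives. Replace the coordinate $y_1$ by $\int_0^{y_1}e^{w-w(0)}dy_1$. Then $m$ becomes a constant multiple of the Lebesgue measure, and all the bounds are preserved.

Restrict each chart to a cube of small fixed size and rescale it to $(-2,2)^d$. Keep only the charts centered on a maximal $r$-separated subset of $\boM^\circ$, where $r$ is small enough for the cubes $(-1,1)^d$ to cover. The overlap is bounded, since each point has a neighborhood of fixed size which is uniformly bi-Lipschitz to a Euclidean ball. This is an atlas of bounded geometry, in which $q$ is tame.

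The derivatives of $F$ along the $X_\ga$ are polynomials in $F$, so $F$ is uniformly smooth in the charts. Let $\phi\in\Mod$ and write $f_\ga\circ\phi=Q_\ga(F)$. Since $\phi$ is symplectic,
$$q_\phi(\xi)=\sum_{\ga\in\Cu}\Bigl(\sum_{\beta\in\Cu}\partial_\beta Q_\ga(F)\,\xi(X_\beta)\Bigr)^2 .$$
Thus $q_\phi$ is uniformly smooth and $q_\phi\le Cq$. The same inequality for $\phi^{-1}$ gives $q\le C'q_\phi$. So $q_\phi$ is tame and $\phi$ is bi-Lipschitz.
\end{proof}

\end{document}
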